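# Conformal dimension and $\ell^p$-actions of small cancellation quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the conformal dimension of the boundary of a small cancellation quotient of an arbitrary hyperbolic group $\Gamma$. In particular, along long cyclic Dehn fillings of $\Gamma$ its upper limit is at most $\max\{1,\operatorname{Confdim}\partial\Gamma\}$. The proof transfers functions of finite $p$-energy from $\Gamma$ to the quotient, and it can be iterated. As a result, every non-cyclic torsion-free hyperbolic group has, for each $p>\max\{2,\operatorname{Confdim}\partial\Gamma\}$, a Tarski monster quotient acting properly by affine isometries on $\ell^p$. There are Tarski monsters, and infinite torsion groups, which have property (T) and act properly on some $\ell^p$.

## 0 Introduction

Let $\Gamma$ be a hyperbolic group and let $\bar\Gamma$ be obtained from it by adding long relators with small overlaps. Then $\bar\Gamma$ is hyperbolic [Ol, De], but its hyperbolicity constant grows with the length of the relators. So does the general upper bound for the Ahlfors regular conformal dimension $\operatorname{Confdim}\partial\bar\Gamma$ that comes from visual metrics. The problem considered here is whether the conformal dimension itself stays under control.

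For free $\Gamma$ this was answered by Mackay [Ma], building on Bourdon and Kleiner [BK]. He showed, for example, that a random group with $\ell^K$ relators of length at most $\ell$ has conformal dimension $2+K+o(1)$. His upper bound uses branching walls in the Cayley complex, which are not available over a general hyperbolic group. Cavallucci's continuity theorem [Cav] assumes a uniform hyperbolicity constant, so it does not apply either.

We give a bound for every $\Gamma$. Let $\ell$ be the length of the shortest relator, $\Delta$ the length of the longest piece, and $M$ the number of relator axes through a vertex (see 1.2). For $p>\max\{1,\operatorname{Confdim}\partial\Gamma\}$ we prove that
$$M\Delta^p\ell^{1-p}\ \text{ sufficiently small}\quad\Longrightarrow\quad \operatorname{Confdim}\partial\bar\Gamma\le p$$
(Theorem 13). For Dehn fillings this gives
$$\limsup_{k\to\infty}\ \operatorname{Confdim}\partial\big(\Gamma/\langle\!\langle g^k\rangle\!\rangle\big)\le\max\{1,\operatorname{Confdim}\partial\Gamma\}.$$
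For closed orientable real hyperbolic manifolds of dimension at least 3, the conformal dimensions converge to that of $\partial\Gamma$ (Theorem 14). We do not prove the reverse inequality for general $\Gamma$.

The second problem concerns limits of hyperbolic groups. Every hyperbolic group acts properly by affine isometries on some $\ell^p$ [Yu], and any $p>\max\{1,\operatorname{Confdim}\partial\Gamma\}$ will do [Bo]. This can be lost completely in a limit: a common quotient of all non-elementary hyperbolic groups has a fixed point on every $L^p$, $p<\infty$ (see [MO]). Infinitely presented classical small cancellation groups do act properly on Hilbert space [AO], but that proof again uses walls, and no infinite Kazhdan group has such an action.

We show that Olshanskii's constructions of torsion quotients and Tarski monster quotients [Ol] can be carried out while keeping a proper action on a fixed $\ell^p$ (Theorem 17). We know of no earlier example of an infinite Kazhdan group without non-abelian free subgroups that acts properly on an $L^p$-space.

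Both results come from one construction. Two shortest lifts of an element of $\bar\Gamma$ must run along opposite halves of a relator axis. We modify a function on $\Gamma$ so that, for each axis, it takes a single value beyond both halves. It then descends to $\bar\Gamma$. Spreading each modification over $n$ steps along the axis reduces its $p$-energy by the factor $n^{1-p}$.

The idea of obtaining cohomology classes from functions constant on a prescribed family of sets is due to Bourdon and Kleiner [BK]. Their sets are relatively far apart, while ours may be nested. Averaging nested cutoffs is the classical estimate for the capacity of a point, and it is also used in the work of Carrasco and Mackay on splittings [CM].

The paper is organized as follows. Section 1 fixes notation and recalls small cancellation theory. Section 2 introduces the functions to be transferred. The modification is defined and estimated in section 3, and it is passed to the quotient in section 4. Section 5 deals with conformal dimension and section 6 with limits. Section 7 contains remarks and an index of symbols.

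## 1 Preliminaries

### 1.1 Gromov products and shadows

Throughout, $\Gamma$ is a non-elementary hyperbolic group with a finite symmetric generating set $S$ and word metric $d$, and $1<p<\infty$. Write $|x|:=d(1,x)$ and
$$(x|y)_z:=\tfrac12\big(d(z,x)+d(z,y)-d(x,y)\big),\qquad (x|y):=(x|y)_1 .$$
Fix an integer $\delta\ge1$ such that geodesic triangles in the Cayley graph are $\delta$-thin and
$$(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta .$$

The *$K$-shadow* of $z$ is
$$\operatorname{Sh}_K(z):=\{x\in\Gamma\mid (1|x)_z\le K\}=\{x\in\Gamma\mid (x|z)\ge|z|-K\}.$$
If $x\in\operatorname{Sh}_K(z)$, then the distance from $z$ to any geodesic $[1,x]$ is bounded in terms of $K$ and $\delta$.

### 1.2 Axes and pieces

A word is *cyclically minimal* if no shorter word represents a conjugate of it in $\Gamma$. Let $\mathcal R$ be a finite non-empty set of cyclically minimal words, and let $\ell$ be their least length. We always assume $\ell>100\delta$. Put $\bar\Gamma:=\Gamma/\langle\!\langle\mathcal R\rangle\!\rangle$, with the word metric given by $S$, and denote the quotient map by $x\mapsto\bar x$.

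An *axis* is a path $L\colon\mathbb Z\to\Gamma$ labelled $\cdots RRR\cdots$ with $R\in\mathcal R^{\pm1}$. Let $\ell(L)$ be the length of $R$, and let $r_L\in\Gamma$ be the element with $r_LL(t)=L(t+\ell(L))$. Subpaths of $L$ of length at most $\ell(L)$ are geodesic. Hence axes are quasigeodesics with constants depending only on $\delta$ [BH, III.H.1.13].

Two axes are *equivalent* if $r_{L'}=r_L^{\pm1}$. In that case $\ell(L)=\ell(L')$, and their Hausdorff distance is bounded in terms of $\delta$.

A *piece* is a subpath of an axis $L$, of length at most $\ell(L)$, whose two endpoints lie within $2\delta$ of one axis not equivalent to $L$. Define:

- $\Delta$ to be the maximum of $1$ and the lengths of all pieces;
- $M$ to be the number of equivalence classes containing an axis through a given vertex.

The number $M$ is at most the total length of the words in $\mathcal R$.

**Lemma 1.** *Let $\sigma\subseteq L$ and $\sigma'\subseteq L'$ be geodesic subpaths of inequivalent axes, with $\sigma$ of length at most $\ell(L)$. If the endpoints of $\sigma$ lie within $A\in\mathbb N$ of $\sigma'$, then $\sigma$ has length at most $\Delta+2A+6\delta$.*

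*Proof.* Geodesic quadrilaterals are $2\delta$-slim. So removing $A+2\delta+1$ edges from each end of $\sigma$ leaves a piece, if it leaves anything. ∎

### 1.3 Small cancellation

**Theorem 2** (Olshanskii). *For each $\mu\in(0,1)$ there is $\kappa$ such that the following hold whenever $\ell$ is sufficiently large and $\Delta/\ell$ is sufficiently small.*

(a) *$\bar\Gamma$ is hyperbolic.*

(b) *Let $x\ne x'$ and $\bar x=\bar x'$. Then there is an equivalence class of axes such that each axis $L$ in it has a subpath, of length between $(1-\mu)\ell(L)$ and $\ell(L)$, lying in the $\kappa$-neighborhood of $[x,x']$.*

(c) *If $\Gamma$ is torsion-free and no element of $\mathcal R$ is a proper power in $\Gamma$, then $\bar\Gamma$ is torsion-free.*

See [Ol, §§6–7] or [Os, §§4–6]; part (b) is the Greendlinger lemma. These references use the conditions $C(\varepsilon,\mu',1,0,\rho)$ and, for (c), $C_1(\varepsilon,\mu',1,0,\rho)$ on the symmetrization of $\mathcal R$. Our hypotheses imply them, as follows.

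An $\varepsilon$-piece comes either from two inequivalent axes, and is then bounded by Lemma 1, or from axes with $r_{L'}=r_L^{-1}$. In the second case the axes run in opposite directions, so the length is bounded in terms of $\varepsilon$ and $\delta$. Under the assumptions of (c), the normalizer of $\langle r_L\rangle$ is $\langle r_L\rangle$. So two disjoint subwords of one relator can be $\varepsilon$-close for more than a bounded length only by way of inequivalent axes, and Lemma 1 applies again. Finally, (b) passes from one axis to its whole class, after adjusting $\mu$ and $\kappa$, because equivalent axes are uniformly close.

By (b), the quotient map is injective on any given ball once $\ell$ is large and $\Delta/\ell$ is small.

## 2 $\mathcal D_p$: functions of finite weighted energy

### 2.1 The definition of $\mathcal D_p$

Give $\mathbb R^m$ the $\ell^p$-norm $|\cdot|$. For $f\colon\Gamma\to\mathbb R^m$ put
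$$\nabla f(z):=\max_{s\in S}|f(zs)-f(z)|,\qquad O_Kf(z):=\sup_{x\in\operatorname{Sh}_K(z)}|f(x)-f(z)|.$$
We write $f\in\mathcal D_p(\Gamma)$ if $\sum_z e^{a|z|}\nabla f(z)^p<\infty$ for some $a>0$. Similar classes are used for self-similar groups in [Ne].

For such $f$, the gradient $\nabla f$ decays exponentially. Summing along a geodesic gives
$$|f(x)-f(y)|\le Ce^{-a(x|y)/p}.\tag{1}$$
So $f$ is bounded and extends continuously to $\Gamma\cup\partial\Gamma$. The class $\mathcal D_p(\Gamma)$ is invariant under left translations.

**Lemma 3.** *If $f\in\mathcal D_p(\Gamma)$ and $K\ge0$, then $\sum_z e^{b|z|}O_Kf(z)^p<\infty$ for some $b>0$.*

*Proof.* Take $b:=a/2$. Let $x\in\operatorname{Sh}_K(z)$ and let $z=y_0,y_1,\dots,y_k=x$ be a geodesic. Each $y_j$ lies in $\operatorname{Sh}_K(z)$, that is, $j\le|y_j|-|z|+2K$. Hölder's inequality gives $|f(x)-f(z)|^p\le C\sum_je^{bj}\nabla f(y_j)^p$. Hence
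$$e^{b|z|}O_Kf(z)^p\le C'\sum_{y\in\operatorname{Sh}_K(z)}e^{b|y|}\nabla f(y)^p .$$
A given $y$ lies in at most $C''(1+|y|)$ of these shadows. Now sum over $z$. ∎

### 2.2 Relation to conformal dimension

Call a hyperbolic group *$p$-separated* if its class $\mathcal D_p$ separates the points of its boundary. For elementary groups we set the conformal dimension equal to $0$. The next statement collects known results.

**Proposition 4.**

(a) *If $p>\operatorname{Confdim}\partial\Gamma$, then $\Gamma$ is $p$-separated.*

(b) *If $\Gamma$ is $p$-separated, then $\operatorname{Confdim}\partial\Gamma\le p$.*

*Proof.* (a) Choose an Ahlfors $Q$-regular metric in the conformal gauge of $\partial\Gamma$, with $Q<p$. Its hyperbolic filling is a graph of bounded valence whose $k$-th level is a $2^{-k}$-net. It is quasiisometric to $\Gamma$, compatibly with the boundaries [BP, §2].

Evaluate a Lipschitz function on these nets. At level $k$ there are $O(2^{kQ})$ vertices and the gradient is $O(2^{-k})$. Thus the $p$-energy at level $k$ decays exponentially, and the pullback to $\Gamma$ lies in $\mathcal D_p(\Gamma)$. Lipschitz functions separate points.

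(b) For one-ended $\Gamma$, the conformal dimension is the infimum of the $q\ge1$ for which continuous functions on $\Gamma\cup\partial\Gamma$ with gradient in $\ell^q$ separate the points of $\partial\Gamma$. This is [BK, Theorem 3.8], which relies on work of Keith–Kleiner and Carrasco Piaggio [Ca].

Virtually free groups have conformal dimension $0$. For any other $\Gamma$, the conformal dimension is the maximum of those of the one-ended vertex groups in a Stallings–Dunwoody decomposition [CM, Theorem 1.1]. These subgroups are quasiconvex, so they are $p$-separated by restriction. ∎

### 2.3 The map $F$ and the cutoffs $\chi_{v,w}$

**Lemma 5.** *If $\Gamma$ is $p$-separated, there are $F\colon\Gamma\to\mathbb R^m$ in $\mathcal D_p(\Gamma)$ and an integer $D\ge1$ such that*

(a) *$|F(x)-F(y)|\ge3$ whenever $(x|y)=0$ and $|x|,|y|\ge D$;*

(b) *$|F(x)-F(y)|\le1$ whenever $(x|y)\ge D$.*

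*Proof.* The pairs in $(\partial\Gamma)^2$ that are limits of pairs with $(x|y)=0$ form a compact set disjoint from the diagonal. Finitely many real-valued functions in $\mathcal D_p(\Gamma)$ separate all these pairs. Use them as the coordinates of $F$, scaled so that $|F(\xi)-F(\zeta)|\ge4$ on that set. For large $D$, part (a) follows by compactness and part (b) by (1). ∎

Let $v$ lie on a geodesic $[1,w]$, at distance at least $D$ from both ends. Let $\psi\colon[0,\infty)\to[0,1]$ equal $1$ on $[0,1]$, equal $0$ on $[2,\infty)$, and be linear in between. Define
$$\chi_{v,w}(x):=\psi\big(|F(v^{-1}x)-F(v^{-1}w)|\big).$$
Since $(x|w)_v-(x|1)_v=(x|w)-|v|$, Lemma 5 gives
$$\chi_{v,w}(x)=\begin{cases}1&\text{if }(x|w)\ge|v|+D,\\ 0&\text{if }(x|w)\le|v|-D.\end{cases}\tag{2}$$
Also
$$|\chi_{v,w}(x)-\chi_{v,w}(y)|\le|F(v^{-1}x)-F(v^{-1}y)|.\tag{3}$$

### 2.4 Jumps along geodesics

For a geodesic $\gamma\colon\{0,\dots,k\}\to\Gamma$, the *jump* of $f$ at time $t$ is
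$$J_f(\gamma,t):=\big|f(\gamma(t)^{-1}\gamma(k))-f(\gamma(t)^{-1}\gamma(0))\big| .$$
By Lemma 5(a), $J_F(\gamma,t)\ge3$ for all but at most $2D$ values of $t$.

**Lemma 6.** *Let $f\in\mathcal D_p(\Gamma)$ and $D'\ge0$. Suppose that, for every $k$ and every geodesic $\gamma$ of length $k$, we have $J_f(\gamma,t)\ge2$ for all but at most $k/2+D'$ values of $t$. Then $\Gamma$ is $p$-separated.*

*Proof.* Let $\gamma$ be a segment of length $k$ in a geodesic joining distinct points $\xi,\zeta\in\partial\Gamma$. For large $k$ there is $t\in[k/8,7k/8]$ with $J_f(\gamma,t)\ge2$. By (1), if $k$ is large enough, then $f(\gamma(t)^{-1}\xi)\ne f(\gamma(t)^{-1}\zeta)$. ∎

## 3 $\tilde f$: the flattening of $f$

### 3.1 The heights $h_i$

Choose one axis $L_i$ in each equivalence class, and put $\ell_i:=\ell(L_i)$. Parameterize $L_i$ so that $e_i:=L_i(0)$ is one of its closest vertices to $1$. A vertex equals $e_i$ for at most $M$ indices, so we can number the axes with $|e_1|\le|e_2|\le\cdots$.

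By thinness of triangles and the choice of $e_i$, we have $(1|L_i(t))_{e_i}\le\delta$ for $|t|\le\ell_i$. Hence
$$|e_i|+|t|-2\delta\le|L_i(t)|\le|e_i|+|t|\qquad\text{for }|t|\le\ell_i.\tag{4}$$
Put
$$w_i^\pm:=L_i(\pm\lfloor\ell_i/2\rfloor),\qquad h_i^\pm(x):=(x|w_i^\pm)-|e_i|,\qquad h_i:=\max\{h_i^+,h_i^-\}.$$
Thus $h_i^\pm(x)$ measures how long $[1,x]$ follows the corresponding half of $L_i$.

**Lemma 7.** *Let $\gamma$ be a geodesic from $1$ to $x$.*

(a) *$\min\{h_i^+(x),h_i^-(x)\}\le\delta$.*

(b) *If $h_i(x)\ge0$, then $x\in\operatorname{Sh}_{2\delta}(e_i)$.*

(c) *For integers $0\le t\le h_i^\pm(x)$, we have $d\big(L_i(\pm t),\gamma(|e_i|+t)\big)\le8\delta$.*

(d) *If $j<i$, then $\min\{h_i(x),\ |e_j|+h_j(x)-|e_i|\}\le\Delta+40\delta$.*

*Proof.* Part (a) follows from $(w_i^+|w_i^-)\le|e_i|$, and part (b) from $(e_i|w_i^\pm)\ge|e_i|-\delta$.

(c) By (4), $(L_i(\pm t)|w_i^\pm)\ge|e_i|+t-2\delta$. Two applications of hyperbolicity give
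$$\big(L_i(\pm t)\,\big|\,\gamma(|e_i|+t)\big)\ge|e_i|+t-4\delta.$$
Both points have length at most $|e_i|+t$, so they are within $8\delta$ of each other.

(d) Let $u$ be the integer part of the minimum; we may assume $u\ge0$. By (c), the vertices $\gamma(|e_i|)$ and $\gamma(|e_i|+u)$ are within $8\delta$ of $L_i(0)$ and $L_i(\pm u)$, for a suitable sign. They are also within $8\delta$ of one geodesic subpath of $L_j$. Lemma 1 gives $u\le\Delta+38\delta$. ∎

### 3.2 The functions $\varphi_i$

For the rest of section 3, $\Gamma$ is $p$-separated and $F$, $D$ are as in Lemma 5. Fix $0<\eta\le1/100$ and put
$$\Lambda:=\Delta+100(\delta+D),\qquad n:=\lfloor\eta\ell\rfloor,\qquad t_i:=\lceil(\tfrac12-4\eta)\ell_i\rceil .$$
Assume $n\ge\Lambda$. Then $t_i\ge46\Lambda$.

Fix geodesics $[1,w_i^\pm]$. For a triple $\alpha=(i,\pm,t)$ with $1\le t\le n$, let $w_\alpha:=w_i^\pm$, and let $v_\alpha\in[1,w_\alpha]$ be the vertex with $|v_\alpha|=|e_i|+t_i+t$. By (4) it lies at distance at least $D$ from both ends. Define
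$$\chi_\alpha:=\chi_{v_\alpha,w_\alpha},\qquad \varphi_i:=\frac1n\sum_{\pm}\sum_{t=1}^n\chi_{(i,\pm,t)} .$$
By (2) and Lemma 7(a), only one sign contributes at any point. So $0\le\varphi_i\le1$, and
$$\varphi_i(x)>0\ \Rightarrow\ h_i(x)>t_i-D,\qquad\quad h_i(x)\ge t_i+n+D\ \Rightarrow\ \varphi_i(x)=1.\tag{5}$$

**Lemma 8.** *The map $\alpha\mapsto v_\alpha$ is injective, and a ball of radius $\Lambda$ contains at most $3\Lambda$ of the vertices $v_\alpha$.*

*Proof.* Suppose $d(z,v_\alpha)\le\Lambda$, where $\alpha=(i,\pm,t)$. Then
$$h_i^\pm(z)\ge t_i-\Lambda\qquad\text{and}\qquad |e_i|+h_i(z)\ge|z|-2\Lambda.$$
If this held for two indices $j<i$, we would have
$$|e_j|+h_j(z)-|e_i|\ge|z|-|e_i|-2\Lambda\ge h_i(z)-2\Lambda\ge t_i-3\Lambda,$$
contradicting Lemma 7(d). So $z$ determines $i$, and by Lemma 7(a) it determines the sign. The remaining parameter $t$ is determined by $|v_\alpha|$, which takes at most $2\Lambda+1$ values. Injectivity follows by taking $z=v_\alpha$. ∎

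### 3.3 The definition and the values of $\tilde f$

Let $f\in\mathcal D_p(\Gamma)$. Define
$$f_0:=f,\qquad f_i:=(1-\varphi_i)\,f_{i-1}+\varphi_i\,f_{i-1}(e_i).\tag{6}$$
For fixed $x$ we have $\varphi_i(x)=0$ once $|e_i|\ge|x|$. So the sequence $f_i(x)$ is eventually constant, and we denote its limit by $\tilde f(x)$. Put
$$I(x):=\{i\mid h_i(x)\ge t_i-\Lambda\}.$$

**Proposition 9.**

(a) *$\tilde f(x)$ is a convex combination of $f(x)$ and the values $f(e_i)$, $i\in I(x)$. In particular,*
$$|\tilde f(x)-f(x)|\le\max_{i\in I(x)}O_{2\delta}f(e_i),$$
*where the maximum over the empty set is $0$.*

(b) *For each $j$, the function $\tilde f$ is constant on $\{x\mid h_j(x)\ge t_j+2n\}$.*

*Proof.* Let $y=x$, or $y=e_i$ with $i\in I(x)$. Then $(x|y)\ge|y|-2\delta$ by Lemma 7(b), and therefore $h_k(x)\ge h_k(y)-3\delta$ for all $k$. By (5), $\varphi_k(y)>0$ implies $k\in I(x)$.

Downward induction in (6) now shows that, for each $j\ge0$, the value $\tilde f(x)$ is a convex combination of the values of $f_j$ on
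$$Y_j:=\{x\}\cup\{e_i\mid i\in I(x),\ i>j\}.$$
The case $j=0$ gives (a).

For (b), let $h_j(x)\ge t_j+2n$, and let $i\in I(x)$ with $i>j$. Since $h_i(x)>\Lambda$, Lemma 7(d) gives $|e_i|\ge|e_j|+h_j(x)-\Delta-40\delta$. By Lemma 7(b) and hyperbolicity,
$$h_j(e_i)\ge h_j(x)-\Delta-43\delta\ge t_j+n+D .$$
Thus $\varphi_j=1$ on $Y_j$, and $\tilde f(x)=f_{j-1}(e_j)$. ∎

### 3.4 The energy of $\tilde f$

**Proposition 10.** *There is $\theta_0>0$, depending only on $\Gamma,S,p,F,D$, with the following property. If $M\Lambda^pn^{1-p}\le\theta_0$, then for every $f\in\mathcal D_p(\Gamma)$ we have $\tilde f\in\mathcal D_p(\Gamma)$ and*
$$\|\nabla\tilde f\|_p\le\|\nabla f\|_p+C_f\,(Mn^{1-p})^{1/p},$$
*where $C_f$ does not depend on $\mathcal R$ or $\eta$.*

*Proof.* The letter $C$ denotes constants depending only on $\Gamma,S,p,F,D$. Put
$$\omega_i:=\sup\{|f_{i-1}(x)-f_{i-1}(e_i)|\ :\ \varphi_i(x)>0\}.$$
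This is finite because $f$ is bounded. By (6),
$$f_i(x)-f_i(y)=(1-\varphi_i(y))\big(f_{i-1}(x)-f_{i-1}(y)\big)-\big(\varphi_i(x)-\varphi_i(y)\big)\big(f_{i-1}(x)-f_{i-1}(e_i)\big).$$
Interchanging $x$ and $y$ if necessary, assume $\varphi_i(x)\ge\varphi_i(y)$. Then the last term has norm at most $\omega_i|\varphi_i(x)-\varphi_i(y)|$.

Define $c_k\colon\Gamma\to[0,\infty)$ by $c_k(v_\alpha):=\omega_j/n$ for $\alpha=(j,\pm,t)$ with $j\le k$, and $c_k:=0$ elsewhere. This is well defined by Lemma 8. By induction,
$$|f_k(x)-f_k(y)|\le|f(x)-f(y)|+\sum_\alpha c_k(v_\alpha)\,|\chi_\alpha(x)-\chi_\alpha(y)|.\tag{7}$$

**Step 1: the variation of one cutoff.** Let $\alpha=(j,\pm,t)$, $v:=v_\alpha$, $w:=w_\alpha$ and $K:=D+7\delta$. Suppose that $x\in\operatorname{Sh}_{2\delta}(z)$ and $\chi_\alpha(x)\ne\chi_\alpha(z)$.

First assume $|z|\ge|v|-D-1$. We claim that
$$z\in\operatorname{Sh}_K(v)\qquad\text{and}\qquad|\chi_\alpha(x)-\chi_\alpha(z)|\le O_KF(v^{-1}z).\tag{8}$$
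By (2), some $y\in\{x,z\}$ has $(y|w)>|v|-D$, and hence $(y|v)\ge|v|-D-\delta$. Also $(z|y)\ge|z|-2\delta$. These inequalities give $(z|v)\ge|v|-K$, which is the first assertion.

Next, $(1|x)_z\le2\delta$ implies $\min\{(1|v)_z,(v|x)_z\}\le3\delta$. If $(1|v)_z\le3\delta$, then
$$(v|x)_z\le d(z,v)\le|v|-|z|+6\delta\le K.$$
So in both cases $(v|x)_z\le K$, that is, $v^{-1}x\in\operatorname{Sh}_K(v^{-1}z)$. The second assertion now follows from (3).

Now assume $|z|<|v|-D-1$. By (2), $\chi_\alpha(z)=0$ and $(x|w)>|v|-D$. In particular $x$ is not a neighbor of $z$.

Suppose further that $z=e_i$ with $i>j$, and that $\varphi_i(x)>0$. Then (5) and Lemma 7(d) give $|v|-D-|z|\le\Delta+40\delta$. Hyperbolicity gives $(z|v)\ge|z|-4\delta$, so $d(z,v)\le|v|-|z|+8\delta\le\Lambda$. Therefore
$$z\in B_\alpha:=\{y\mid v_\alpha\in\operatorname{Sh}_{4\delta}(y),\ d(y,v_\alpha)\le\Lambda\}.\tag{9}$$
The set $B_\alpha$ lies within a bounded distance of a geodesic segment of length at most $C\Lambda$. So it has at most $C\Lambda$ elements.

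Define
$$T_1c(z):=\sum_{v:\ z\in\operatorname{Sh}_K(v)}c(v)\,O_KF(v^{-1}z),\qquad T_2c(z):=\sum_{\alpha:\ z\in B_\alpha}c(v_\alpha).$$
Neighbors of $z$ lie in $\operatorname{Sh}_{2\delta}(z)$, and the support of $\varphi_i$ lies in $\operatorname{Sh}_{2\delta}(e_i)$. Hence (7), (8) and (9) give
$$\nabla f_k\le\nabla f+T_1c_k,\qquad\quad \omega_i\le\big(O_{2\delta}f+T_1c_{i-1}+T_2c_{i-1}\big)(e_i).\tag{10}$$

**Step 2: the norms of $T_1$ and $T_2$.** By Lemma 3, choose $b_F,b_f>0$ with
$$\sum_ze^{b_F|z|}O_KF(z)^p<\infty,\qquad A_f^p:=\sum_ze^{b_f|z|}O_{2\delta}f(z)^p<\infty .$$
Put $b:=\min\{b_F/2,\ b_f,\ 1/\max_i\ell_i\}$ and $\|u\|^p:=\sum_ze^{b|z|}|u(z)|^p$. The number $b$ depends on $\mathcal R$, but the constants below do not.

For given $z$ and $r$, at most $C$ vertices $v$ satisfy both $z\in\operatorname{Sh}_K(v)$ and $d(v,z)=r$. By Hölder's inequality,
$$T_1c(z)^p\le C\sum_vc(v)^p\,O_KF(v^{-1}z)^p\,e^{b_Fd(v,z)/2}.$$
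Multiply by $e^{b|z|}\le e^{b|v|}e^{b_Fd(v,z)/2}$ and sum over $z$. This gives $\|T_1c\|\le C\|c\|$.

By Lemma 8, the sum defining $T_2c(z)$ has at most $3\Lambda$ terms. Each $\alpha$ occurs for at most $C\Lambda$ points $z$, and $b\Lambda\le1$. Hence $\|T_2c\|\le C\Lambda\|c\|$.

**Step 3: summation.** Let $\Omega_k^p:=\sum_{i\le k}e^{b|e_i|}\omega_i^p$. Each index $j$ has $2n$ vertices $v_\alpha$, and they satisfy $b|v_\alpha|\le b|e_j|+1$. So
$$\|c_k\|\le Cn^{(1-p)/p}\,\Omega_k.$$
A vertex equals $e_i$ for at most $M$ indices. Hence (10) implies
$$\Omega_k\le M^{1/p}A_f+C\,(M\Lambda^pn^{1-p})^{1/p}\,\Omega_k .$$
Choose $\theta_0$ so that the coefficient of $\Omega_k$ on the right is at most $1/2$. Since $\Omega_k$ is finite, we get $\Omega_k\le2M^{1/p}A_f$. Therefore
$$\|T_1c_k\|\le CA_f\,(Mn^{1-p})^{1/p}\qquad\text{for all }k.$$
Let $k\to\infty$ in the first inequality of (10). Both assertions follow by monotone convergence, because $\|\cdot\|_p\le\|\cdot\|$. ∎

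## 4 Passing to the quotient

### 4.1 Short lifts

Call $x\in\Gamma$ *$B$-short* if $|x|\le|\bar x|+B$. An axis $L$ projects to a loop of length $\ell(L)$ in $\bar\Gamma$. This has the following consequence.

$(*)$ *If $x$ is $B$-short and a subpath of $[1,x]$ has both endpoints within $A$ of an axis $L$, then the subpath has length at most $\ell(L)/2+2A+B$.*

**Lemma 11.** *Fix $B\ge0$ and $0<\eta\le1/100$. Suppose that $\ell$ is sufficiently large and $\Delta/\ell$ is sufficiently small. If $x\ne x'$ are $B$-short and $\bar x=\bar x'$, then for some $i$,*
$$h_i(x),\ h_i(x')\ge(\tfrac12-2\eta)\ell_i+1 .$$

*Proof.* The constants $A_1,A_2,A_3$ below do not depend on $\mathcal R$, $x$ or $x'$. Apply Theorem 2(b) with $\mu=\eta$. We obtain an index $i$ and integers $s<s'$ with $(1-\eta)\ell_i\le s'-s\le\ell_i$, such that $L_i(s)$ and $L_i(s')$ lie within $A_1$ of $[1,x]\cup[1,x']$.

By $(*)$, these two points cannot both be within $A_1$ of the same one of the two geodesics. Say $L_i(s')$ is close to $[1,x]$ and $L_i(s)$ is close to $[1,x']$.

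Since $e_i$ is a closest point of $L_i$ to $1$, the path $[1,e_i]$ followed by either ray of $L_i$ is a uniform quasigeodesic. So the part of $L_i$ between $0$ and $s'$ is uniformly close to $[1,x]$. Applying $(*)$ to its initial segment of length $\min\{|s'|,\ell_i\}$ gives $|s'|\le\ell_i/2+A_2$. Likewise $|s|\le\ell_i/2+A_2$. Consequently
$$s',\ -s\ \ge\ (\tfrac12-\eta)\ell_i-A_2 .$$

Now $(x|L_i(s'))\ge|L_i(s')|-A_1$, and by (4),
$$(L_i(s')|w_i^+)\ge|e_i|+\min\{s',\lfloor\ell_i/2\rfloor\}-2\delta.$$
Thus $h_i^+(x)\ge(\frac12-\eta)\ell_i-A_3$. The same bound holds for $h_i^-(x')$. It remains to take $\ell$ with $\eta\ell\ge A_3+1$. ∎

### 4.2 The transfer theorem

Put
$$\nu_p(\mathcal R):=M\Delta^p\ell^{1-p}.$$
Since $M,\Delta\ge1$, making $\nu_p(\mathcal R)$ small forces $\ell$ to be large and $\Delta/\ell$ to be small. Note also that a geodesic in $\bar\Gamma$ lifts to a geodesic in $\Gamma$.

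**Theorem 12.** *Let $\Gamma$ be $p$-separated, $f\in\mathcal D_p(\Gamma)$ and $0<\epsilon<1$. There is $\theta>0$ such that, if $\nu_p(\mathcal R)\le\theta$, then $\bar\Gamma$ is hyperbolic and there is $\bar f\in\mathcal D_p(\bar\Gamma)$ with the following properties.*

(a) *$\bar f$ takes values in the convex hull of $f(\Gamma)$.*

(b) *$\|\nabla\bar f\|_p\le\|\nabla f\|_p+\epsilon$.*

(c) *If $\bar\gamma$ is a geodesic of length $k$ in $\bar\Gamma$ and $\gamma$ is a lift of it, then $J_{\bar f}(\bar\gamma,t)\ge J_f(\gamma,t)-\epsilon$ for all but at most $\epsilon k$ values of $t$.*

*Proof.* Let $\eta:=\epsilon/100$. Choose an integer $r\ge0$ such that $O_{2\delta}f(z)\le\epsilon/2$ whenever $|z|>r$. For small $\theta$ we have $n\ge\Lambda$, and Theorem 2, Proposition 10 and Lemma 11 (with $B=2$) all apply.

We have $t_i+2n\le(\frac12-2\eta)\ell_i+1$. So by Lemma 11 and Proposition 9(b), $\tilde f$ takes the same value at all $2$-short lifts of an element of $\bar\Gamma$. Define $\bar f$ to be this value. Part (a) follows from Proposition 9(a).

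If $x$ is $0$-short and $s\in S$, then $xs$ is $2$-short. Hence $\nabla\bar f(\bar x)=\nabla\tilde f(x)$, and also $|\bar x|=|x|$. By Proposition 10, $\bar f\in\mathcal D_p(\bar\Gamma)$, and (b) holds for small $\theta$.

For (c), put $x_t:=\gamma(t)^{-1}\gamma(k)$. This element is $0$-short. Call $t$ *bad* if some $i\in I(x_t)$ has $|e_i|\le r$. If $t$ is not bad, Proposition 9(a) gives $|\bar f(\bar x_t)-f(x_t)|\le\epsilon/2$.

Let $t$ be bad, with index $i$, and put $L:=\gamma(t)L_i$. Then $h_i(x_t)\ge(\frac12-5\eta)\ell(L)$. By Lemma 7(c), the vertices of $\gamma$ at times in
$$\big[\,t+r,\ t+(\tfrac12-5\eta)\ell(L)\,\big]\subseteq[0,k]$$
lie within $8\delta$ of a geodesic subpath of $L$.

Let $t'\in[t,t+\ell(L)/4]$ be another bad time, with axis $L'$. The two displayed intervals overlap in length at least $\ell/5-r$. For small $\theta$, Lemma 1 then shows that $L$ and $L'$ are equivalent. So $\ell(L')=\ell(L)$, and $\gamma$ is uniformly close to $L$ on both intervals. By $(*)$,
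$$t'-t+(\tfrac12-5\eta)\ell(L)-r\le\ell(L)/2+C,$$
where $C$ depends only on $\delta$. For small $\theta$, the window $[t,t+\ell(L)/4]$ therefore contains at most $6\eta\ell(L)$ bad times.

Start a window at the first bad time, then at the first bad time after that window, and so on. These windows are disjoint and lie in $[0,k]$. So there are at most $24\eta k$ bad times.

The same argument applies to the reversed geodesic, that is, to the elements $\gamma(t)^{-1}\gamma(0)$. Outside at most $48\eta k\le\epsilon k$ times, both terms in the jump change by at most $\epsilon/2$. ∎

## 5 The conformal dimension of quotients

### 5.1 General relators

**Theorem 13.** *Let $\Gamma$ be a non-elementary hyperbolic group.*

(a) *For each $p>\max\{1,\operatorname{Confdim}\partial\Gamma\}$ there is $\theta>0$ such that $M\Delta^p\ell^{1-p}\le\theta$ implies that $\bar\Gamma$ is hyperbolic and $\operatorname{Confdim}\partial\bar\Gamma\le p$.*

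(b) *Along any sequence of sets $\mathcal R$ with $\Delta/\ell\to0$,*
$$\limsup\operatorname{Confdim}\partial\bar\Gamma\le\max\Big\{\operatorname{Confdim}\partial\Gamma,\ \limsup\frac{\log(M\ell)}{\log(\ell/\Delta)}\Big\}.$$

*Proof.* (a) By Proposition 4(a), $\Gamma$ is $p$-separated. Apply Theorem 12 to the map $F$ of Lemma 5, with $\epsilon=1/2$. The resulting $\bar F$ satisfies the hypothesis of Lemma 6 with $D'=2D$. So $\bar\Gamma$ is $p$-separated, and Proposition 4(b) applies.

(b) The right-hand side is at least $1$. If $p$ exceeds it, then $\nu_p(\mathcal R)=M\ell\,(\Delta/\ell)^p\to0$, and (a) applies. ∎

For example, take $O(\ell^K)$ relators of length comparable to $\ell$, with pieces of length $\ell^{o(1)}$. The bound is then $\max\{\operatorname{Confdim}\partial\Gamma,\,2+K\}$. By [Ma], random quotients of free groups attain it in the limit.

### 5.2 Dehn fillings

Let $g\in\Gamma$ have infinite order, and let $E$ be the maximal elementary subgroup containing it. Let $k$ range over the positive integers for which $\langle g^k\rangle$ is normal in $E$. If $\Gamma$ is torsion-free, these are all the positive integers. Put $\Gamma(k):=\Gamma/\langle\!\langle g^k\rangle\!\rangle$. For large $k$ this group is non-elementary hyperbolic [Ol, De].

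**Theorem 14.**

(a) $\displaystyle\limsup_{k\to\infty}\operatorname{Confdim}\partial\Gamma(k)\le\max\{1,\operatorname{Confdim}\partial\Gamma\}$.

(b) *If $\Gamma$ is the fundamental group of a closed orientable real hyperbolic manifold of dimension $N\ge3$, then $\operatorname{Confdim}\partial\Gamma(k)\to N-1$.*

*Proof.* (a) Let $\mathcal R_k$ consist of one cyclically minimal word for the conjugacy class of $g^k$. Its length tends to infinity with $k$.

An axis with $r_L=ug^{\pm k}u^{-1}$ lies at a Hausdorff distance from $uE$ that is bounded independently of $k$. By normality, inequivalent axes give distinct cosets. A ball of given radius meets boundedly many cosets of $E$. Neighborhoods of given radius of two distinct cosets have intersection of uniformly bounded diameter. So $M$ and $\Delta$ are bounded, and
$$\nu_p(\mathcal R_k)\to0\qquad\text{for every }p>1.\tag{11}$$
Now apply Theorem 13(a).

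(b) Since $\operatorname{Confdim}\partial\Gamma=N-1$, only the lower bound remains. For large $k$, the excision theorem for Dehn fillings [PS] gives
$$H^*(\Gamma(k),E/\langle g^k\rangle;\mathbb Q)\cong H^*(\Gamma,E;\mathbb Q).$$
As $E\cong\mathbb Z$ and $N\ge3$, it follows that $H^N(\Gamma(k);\mathbb Q)\ne0$. The rational cohomological dimension of a hyperbolic group is at most one plus the topological dimension of its boundary [BM]. Thus $N-1\le\dim\partial\Gamma(k)\le\operatorname{Confdim}\partial\Gamma(k)$. ∎

## 6 Monsters acting on $\ell^p$

By a *Tarski monster* we mean a non-abelian torsion-free group all of whose proper subgroups are cyclic.

### 6.1 The choice of relators

**Lemma 15.** *Let $\Gamma$ be torsion-free, $H\le\Gamma$ non-cyclic, $s\in\Gamma\setminus H$ and $p>2$. There are elements $r\in sH$, which are not proper powers, whose cyclically minimal words $R$ have $\nu_p(\{R\})$ arbitrarily small.*

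*Proof.* By [Ka], $H$ contains a free subgroup $P=\langle a,b\rangle$ of rank two which is malnormal and quasiconvex in $\Gamma$. Consequently, neighborhoods of given radius of two distinct left cosets of $P$ have intersection of uniformly bounded diameter.

Let $W$ be a positive word in $a,b$, of length $2^q+q-1$, containing each positive word of length $q$ exactly once (a de Bruijn word). Put $r:=sW$, and let $\Pi$ be the path through the powers of $r$ labelled $\cdots sWsW\cdots$. Call its subpaths labelled by these copies of $W$ *blocks*.

Consecutive blocks lie in the distinct cosets $r^kP$ and $r^ksP$. So the Gromov products at the junctions are bounded independently of $q$. For large $q$, the path $\Pi$ is therefore a quasigeodesic with constants independent of $q$. It follows that $\ell$ is comparable to $2^q$, and that an axis with $r_L=ur^{\pm1}u^{-1}$ is uniformly close to $u\Pi$.

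Suppose that $u\Pi$ and $u'\Pi$ stay uniformly close along a length greater than $Cq$, where $C$ is a large constant. Then a block of one stays close to a block of the other along a fixed proportion of $Cq$. So the two blocks lie in the same coset of $P$. This coset is a quasiisometrically embedded tree, so for large $C$ the blocks share at least $q$ consecutive edges of the tree.

Both blocks traverse these edges in the positive direction. By the choice of $W$, they have the same initial vertex. Thus $ur^ks=u'r^{k'}s$ for some $k,k'$, which means $u'\in u\langle r\rangle$.

This shows that $\Delta=O(q)=O(\log\ell)$. It also shows that the centralizer of $r$ is $\langle r\rangle$, so $r$ is not a proper power. Since $M\le\ell$, we get $\nu_p(\{R\})=O(\ell^{2-p}\log^p\ell)\to0$. ∎

### 6.2 Centralizers

The following is standard in small cancellation theory (compare [Ol]). We include a proof for our form of the hypotheses.

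**Lemma 16.** *Let $\Gamma$ be torsion-free and $\rho>0$. Suppose that no element of $\mathcal R$ is a proper power, that $\ell$ is sufficiently large, and that $\Delta/\ell$ is sufficiently small. If $g\ne1$ and $|g|\le\rho$, then the centralizer of $\bar g$ is the image of the centralizer of $g$.*

*Proof.* Let $\bar u$ commute with $\bar g$, where $u$ is $0$-short, and suppose $ug\ne gu$. Both elements are $2\rho$-short. Lemma 11 gives an index $i$ with $h_i(gu)\ge\ell_i/3$ and $h_i(u)\ge h_i(ug)-\rho\ge\ell_i/3$.

The geodesics $g[1,u]$ and $[1,gu]$ synchronously fellow travel, with a constant depending only on $\rho$ and $\delta$. So by Lemma 7(c), between times $|e_i|$ and $|e_i|+\lfloor\ell_i/3\rfloor$ the geodesic $[1,u]$ is uniformly close to geodesic subpaths of both $L_i$ and $g^{-1}L_i$. By Lemma 1 these axes are equivalent.

Hence $g$ normalizes $\langle r_{L_i}\rangle$, so $g\in\langle r_{L_i}\rangle$ and $\bar g=1$. This contradicts injectivity of the quotient map on the ball of radius $\rho$. ∎

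### 6.3 The limit

**Theorem 17.** *Let $\Gamma$ be a non-elementary hyperbolic group.*

(a) *If $p>\max\{1,\operatorname{Confdim}\partial\Gamma\}$, then $\Gamma$ has an infinite torsion quotient $G$ acting properly by affine isometries on $\ell^p$.*

(b) *If $\Gamma$ is torsion-free and $p>\max\{2,\operatorname{Confdim}\partial\Gamma\}$, then $\Gamma$ has a simple Tarski monster quotient $G$ acting properly by affine isometries on $\ell^p$.*

*In both cases the linear part is a finite sum of copies of the regular representation, and the cocycle $\beta$ satisfies $\|\beta(g)\|_p^p\ge|g|-C$ for some constant $C$.*

*Proof.* **The sequence of quotients.** Take $F$ and $D$ from Lemma 5, and put $\Gamma_0:=\Gamma$ and $F_0:=F$. We construct non-elementary hyperbolic quotients $\Gamma_0\to\Gamma_1\to\cdots$ and maps $F_j\in\mathcal D_p(\Gamma_j)$.

At step $j$ we either change nothing, or add one relator and obtain $F_{j+1}$ from $F_j$ by Theorem 12 with $\epsilon=2^{-j-2}$. These numbers sum to $1/2$. Inductively, the maps $F_j$ are uniformly bounded, $\|\nabla F_j\|_p\le\|\nabla F\|_p+1$, and every geodesic $\gamma$ of length $k$ in $\Gamma_j$ satisfies
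$$J_{F_j}(\gamma,t)\ge2\quad\text{for all but at most }k/2+2D\text{ values of }t.\tag{12}$$
By Lemma 6, each $\Gamma_j$ is $p$-separated, so Theorem 12 is available at the next step. We also require $\Gamma_j\to\Gamma_{j+1}$ to be injective on the ball of radius $j+4$. All these requirements are met when the relator has sufficiently small $\nu_p$ over $\Gamma_j$.

In case (a), enumerate the elements of $\Gamma$. If the $j$-th element has infinite order in $\Gamma_j$, kill a sufficiently large power of it as in 5.2. This is possible by (11).

In case (b), enumerate the triples $(a,b,s)\in\Gamma\times\Gamma\times S$, and consider the image of the $j$-th triple in $\Gamma_j$. If $a$ and $b$ do not commute and $s\notin\langle a,b\rangle$, add a relator from Lemma 15 with $H=\langle a,b\rangle$. Choose it so that Lemma 16 also applies, with $\rho=j+4$. Then $s\in\langle a,b\rangle$ in $\Gamma_{j+1}$. The new group is torsion-free by Theorem 2(c). It is non-abelian by injectivity on the ball of radius $4$, so it is non-elementary.

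Let $G$ be the direct limit. Its ball of radius $j+4$ is identified with that of $\Gamma_j$. In particular $G$ is infinite.

**The algebraic properties.** In case (a), $G$ is a torsion group by construction.

In case (b), $G$ is torsion-free and non-abelian, and any two non-commuting elements generate it. So its proper subgroups are abelian. Every commutation relation in $G$ holds at a finite stage. By Lemma 16, the centralizer of a non-trivial element of $G$ is therefore the image of a centralizer of a non-trivial element of some $\Gamma_j$, and so it is cyclic. Thus all proper subgroups of $G$ are cyclic.

A non-trivial proper normal subgroup would be infinite cyclic, and its centralizer would be a cyclic subgroup of index at most two. A torsion-free virtually cyclic group is abelian, so this is impossible. Hence $G$ is simple.

**The action.** Using the identification of balls, pass to a subsequence along which $F_j$ converges pointwise to a map $F_\infty\colon G\to\mathbb R^m$. By Fatou's lemma, $\nabla F_\infty\in\ell^p(G)$. A geodesic in $G$ lifts to a geodesic in every $\Gamma_j$, and it has only finitely many times. So (12) holds for $F_\infty$.

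Define
$$\beta(g)(x):=F_\infty(xg)-F_\infty(x).$$
This is a cocycle for the right regular representation on $\ell^p(G;\mathbb R^m)$. Let $\gamma$ be a geodesic from $1$ to $g$. The points $\gamma(t)^{-1}$ are distinct, and $|\beta(g)(\gamma(t)^{-1})|=J_{F_\infty}(\gamma,t)$. By (12),
$$\|\beta(g)\|_p^p\ge|g|-4D.$$
So the affine action defined by $\beta$ is proper. ∎

### 6.4 Kazhdan examples

Let $\Gamma$ be a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. It has property (T), and the Carnot metric on its boundary is Ahlfors $10$-regular. Property (T) passes to quotients. So Theorem 17 gives the following.

**Theorem 18.** *For each $p>10$ there are a simple Tarski monster and an infinite finitely generated torsion group, both with property (T), which act properly by affine isometries on $\ell^p$.*

## 7 General remarks

### 7.1 The limits of the estimates

Theorem 13 is an upper bound. It is attained in the limit in the examples of 5.1 and Theorem 14(b). We do not know whether the conformal dimension converges along the cyclic Dehn fillings of every one-ended hyperbolic group.

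For free $\Gamma$ and $\Delta=\ell^{o(1)}$, Theorem 13(b) agrees asymptotically with Mackay's bound. When the pieces are as long as a power of $\ell$, his bound for free $\Gamma$ is better.

The exponents used in Theorem 17(a) are not bounded, so that theorem says nothing about Burnside groups.

### 7.2 Index of symbols

| Symbol | Subsection | Symbol | Subsection |
|---|---|---|---|
| $(x\mid y)$, $\operatorname{Sh}_K$ | 1.1 | $J_f$ | 2.4 |
| $\ell$, $\Delta$, $M$, $r_L$ | 1.2 | $e_i$, $w_i^\pm$, $h_i$ | 3.1 |
| $\nabla f$, $O_Kf$, $\mathcal D_p$ | 2.1 | $\Lambda$, $n$, $t_i$, $\varphi_i$ | 3.2 |
| $p$-separated | 2.2 | $\tilde f$, $I(x)$ | 3.3 |
| $F$, $D$, $\chi_{v,w}$ | 2.3 | $\nu_p$, $\bar f$ | 4.2 |
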